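\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{qst}{Question}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\PP{\mathbb P}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cT{\mathcal T}
\def\sD{\mathsf D}\def\sm{\mathsf m}\def\hh{\hat h}\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Galois orbits of periodic points]{Galois orbits of periodic points in one-parameter families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree $d\ge2$ over the function field of a complex curve, which is neither isotrivial nor Latt\`es. We prove that its points of exact period $n$ form a number of Galois orbits that is bounded independently of $n$. Each orbit has cardinality comparable to $d^{n/q}$ for a bounded integer $q$, and only $O(D)$ periodic points have degree at most $D$.
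\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
In an algebraic family of rational maps, the points of exact period $n$ sweep out a curve, called the $n$-th dynatomic curve. This paper is concerned with the number of its irreducible components.

For the family $z^2+t$ these curves are irreducible by a theorem of T.~Bousch~\cite{bousch}. The result was extended to $z^d+t$ and to some other polynomial families by Lau and Schleicher~\cite{LS}, Morton~\cite{morton}, and Gao and Ou~\cite{GO}. Irreducibility fails in general, for instance in the presence of an automorphism~\cite{manes}. What one may hope for in an arbitrary family is a bound on the number of components, much as the Galois image on the torsion of a non-isotrivial elliptic curve has bounded index. We prove such a bound.

Let $K$ be the function field of a complex algebraic curve. Let $f\in K(z)$ have degree $d\ge2$, and assume that $f$ is conjugate over $\bar K$ neither to a map defined over $\C$ nor to a Latt\`es map. The \emph{degree} of a point $P\in\PP^1(\bar K)$ is $[K(P):K]$.

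\begin{Theorem}\label{thm:A}
There exists $C>0$ such that for every $n$ the points of exact period $n$ of $f$ form at most $C$ Galois orbits over $K$.
\end{Theorem}

This is a consequence of two more precise statements.

\begin{Theorem}\label{thm:B}
There exists $C>0$ such that the degree $D$ of any point of exact period $n$ satisfies
$$C^{-1}d^{n/q}\le D\le C\,d^{n/q}$$
for some integer $1\le q\le C$.
\end{Theorem}

\begin{Theorem}\label{thm:C}
There exists $C>0$ such that for every $D\ge1$ at most $CD$ periodic points have degree at most $D$.
\end{Theorem}

In particular all but $O(d^{n/2})$ points of period $n$ have degree at least $d^n/C$. Theorem~\ref{thm:C} is sharp since $f^n$ has about $d^n$ fixed points. Values $q>1$ occur when $f$ has an automorphism. Theorem~\ref{thm:A} is false for isotrivial maps and for Latt\`es maps.

The growth of the degree and gonality of dynatomic curves was studied in special families by Doyle and Poonen~\cite{DP}, and by Doyle and Faber~\cite{DF}. The closest general result is due to Z.~Ji and J.~Xie~\cite{JX}. Under our assumptions they show that the gonality of these curves tends to infinity and that their genus is superlinear in their degree. Their theorem does not bound the number of components.

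\smallskip

The proof counts in two ways the branch points of a periodic curve of degree $D$ over the parameter space. Write $N$ for the integer part of $\log_dD$, and $L$ for the critical height of $f$. Non-Archimedean potential theory at the punctures shows that there are at most $(LN+O(1))D$ branch points (\S\ref{sec:1}). On the other hand, when the $j$-th point of the cycle passes close to a critical point, the curve has non-trivial monodromy around a small circle. Each index $j$ accounts for $LD$ branch points in this way (\S\ref{sec:4}), so that different indices have to share them. Equidistribution and the Liouville inequality (\S\ref{sec:3}) show that two indices sharing a branch point are at least $N-O(1)$ apart. The two counts then force these gaps to be $N+O(1)$, which gives $n=qN+O(1)$.

The argument only tolerates a relative error $O(1/N)$. We must therefore work at parameters whose distance to the punctures is almost as small as $e^{-N}$. The estimates needed there are proved in \S\ref{sec:2}.

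Several ingredients adapt known ideas. The energy estimates go back to Baker~\cite{baker06} and to Favre and Rivera-Letelier~\cite{FRL06}. Lemma~\ref{lem:MW} is a Milnor--Wood inequality, which we use as Yamanoi's theorem~\cite{yamanoi} is used for moving targets. The growth of derivatives along typical critical orbits was studied by De Th\'elin, Gauthier and Vigny~\cite{DGV}. The local picture in \S\ref{sec:4} imitates the pairing between the center and the root of a small copy of the Mandelbrot set.

\bigskip
\noindent{\bf Notation}. The letters $C,C_0,C_1$ and $b$ denote large and small positive constants, which depend only on the family and may change from line to line. Distances and the norms $\|\cdot\|$ of derivatives are spherical. The form $\omega$ is the spherical area form of mass $1$, and $h$ is the absolute Weil height. A \emph{generic} algebraic number is one outside a finite set, which may depend on all the data at hand.

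\section{Periodic curves and their punctures}\label{sec:1}
In this section we bound the ramification and the period of a periodic curve in terms of its degree. The arguments take place over the function field.

\subsection{The general setup}
The theorems are insensitive to a finite extension of $K$ and to finitely many cycles.

We may also assume that $f$ is defined over $\bar\Q$. Indeed by McMullen's theorem~\cite{mcm} our hypothesis means that some multiplier is non-constant. Spread $(K,f)$ out over a finitely generated $\bar\Q$-algebra. Specialize at a $\bar\Q$-point where the curve remains smooth and connected, the degree remains $d$, and this multiplier remains non-constant. The new map has finitely many parabolic points, and their multiplicities as fixed points of the iterates are bounded. Outside finitely many cycles, specialization is thus injective on periodic points and preserves the period. A Galois orbit specializes to a union of orbits, so the three theorems for the new map imply them for $f$.

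From now on $K=\bar\Q(\bar B)$, where the projective curve $\bar B$ and the map $f$ are defined over a number field $k$. We write $\hh(x)=\lim d^{-l}\deg f^l(x)$ for the canonical height over $K$. It vanishes exactly at preperiodic points~\cite{baker09}. We may assume that the critical points are defined over $k(\bar B)$.

A critical point $c$ is \emph{active} if $\hh(c)>0$. Active critical points exist by~\cite{mcm}. Denote by $e_c$ the local degree at $c$, and set
$$c_l=f^l(c),\qquad L=\sum_c(e_c-1)\hh(c).$$
Fix $l_0$ such that $c_l$ is not critical when $c$ is active and $l\ge l_0$. For a wandering point $x$, let $E_x$ be the local degree of $f^l$ at $x$ for $l$ large.

Choose the coordinate $z$ and a finite set $S$ such that the following holds on $B=\bar B\setminus S$. The map $f$ has good reduction. The critical points are finite and pairwise distinct. For $c$ active, $c_1$ and $c_{l_0}$ are finite and $f^{l_0}$ has local degree exactly $E_c$ at $c$. Finally there is an \'etale function $t:B\to\mathbb A^1$. We also fix a regular function $\psi$ on $B$ with a pole at every point of $S$.

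We shall often use that \emph{only one periodic curve passes through a superattracting point}, since such a point is a simple fixed point of every iterate that fixes it.

\subsection{Energy estimates}
For $v\in\bar B$ let $\lambda_v=-\log\dist_v$ on the Berkovich line over the completed algebraic closure of $K_v$. Let $\mu_v$ be the equilibrium measure and
$$g_v(x,y)=\lambda_v(x,y)+\hat g_v(x)+\hat g_v(y)$$
the Arakelov--Green function. We use the following facts from~\cite[Chapter 10]{BR}.
\begin{itemize}
\item The function $\hat g_v$ is zero for $v\notin S$. Its oscillation on a ball of radius $e^{-T}$ is at most $Ce^{-bT}$.
\item The kernel $g_v$ is positive semi-definite, and $g_v(f(x),y)=\sum_{f(y')=y}g_v(x,y')$.
\item For $x\ne y$ in $\PP^1(\bar K)$ one has $\sum_v\langle g_v(x,y)\rangle=\hh(x)+\hh(y)$, where $\langle\cdot\rangle$ is the average over Galois conjugates.
\end{itemize}
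For finite sets, $g_v(X,Y)$ is the sum over all ordered pairs of distinct points. We identify a closed ball with its Berkovich point.

Let $X$ consist of $q\ge2$ periodic points. Put $T=C_0\log q$ with $C_0$ large, and let $\tilde x$ be the ball of radius $e^{-T}$ around $x$. For $v\in S$ set
$$\mathsf E_v=\sum_{x,x'}g_v(\tilde x,\tilde x')\ge0,\qquad \mathsf A_v=\sum_{x\ne x'}(\lambda_v(x,x')-T)^+.$$
Then $g_v(X,X)=\mathsf E_v+\mathsf A_v-qT+O(q)$, so that
\begin{equation}\label{eq:energy}
\sum_{v\notin S}\langle g_v(X,X)\rangle+\sum_{v\in S}\langle\mathsf E_v+\mathsf A_v\rangle\le Cq\log q.
\end{equation}
By the Cauchy--Schwarz inequality, any ball $\eta$ of radius at least $e^{-T}$ satisfies
\begin{equation}\label{eq:CS}
|g_v(X,\eta)|\le C\big(1+\sqrt{\mathsf E_v\log q}\,\big).
\end{equation}

\begin{lemma}\label{lem:NA}
Let $X$ be the Galois orbit of a point of period $n$ and degree $D\ge2$, and let $v\in S$.
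\begin{enumerate}
\item One has $|g_v(X,\eta)|\le C\sqrt D\log D$ for every ball $\eta$ of radius at least $D^{-C_0}$.
\item For $1\le T\le C_0\log D$, a ball of radius $e^{-T}$ contains at most $C(De^{-bT}+\sqrt D\log D)$ points of $X$.
\item Outside finitely many cycles, $\lambda_v(x,c)\le Cn$ for all $x\in X$ and all critical points $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first point follows from~\eqref{eq:energy} and~\eqref{eq:CS}. For the second, subtract the estimates for two concentric balls of radii $e^{-T}$ and $e^{1-T}$. If the third fails with $C$ large, then the multiplier of $x$ has $v$-adic norm less than $1$. The cycle is then attracting for all complex parameters near $v$. By Fatou's theorem this happens for at most $2d-2$ cycles.
\end{proof}

\subsection{An upper bound for the ramification}
Let $P$ be a periodic point of degree $D$ with Galois orbit $X$. Denote by $R$ the degree of the ramification divisor over $B$ of the curve with function field $K(P)$. A point of ramification index $e$ contributes at least $e-1$ to $g_v(X,X)$, hence $R\le\sum_{v\notin S}g_v(X,X)$.

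\begin{proposition}\label{prop:R}
One has $R\le D(L\log_dD+C)$.
\end{proposition}
\begin{proof}
Write $D=\sum_id^{k_i}$ with $k_1\ge k_2\ge\cdots$, each exponent occurring less than $d$ times. Choose generic constants $y_i$, starting from the last index. Put $Y_i=f^{-k_i}(y_i)$ and $Y=\bigcup Y_i$.

Fix $v\in S$. By genericity the residue disk of $y_i$ contains no point of $f^{k_i}(X)$, and no point of $f^{k_i}(Y_{i'})$ with $i'>i$. Its preimage under $f^{k_i}$ consists of disks of radii $\|(f^{k_i})'(y)\|^{-1}$ around the points $y\in Y_i$. For $x\in X$ and $y\in Y_i$ we get
$$g_v(x,y)\le\log\|(f^{k_i})'(y)\|+C=-g_v(y,Y_i)+O(1).$$
For $i<i'$ we have $g_v(Y_i,Y_{i'})=O(d^{k_{i'}})$, and these terms add up to $O(D)$. Moreover $g_v(X,Y)=\sum_ig_v(f^{k_i}(X),y_i)=O(D)$. This follows from Lemma~\ref{lem:NA}(1) for the unit ball, to which $y_i$ is arbitrarily close in the Berkovich topology.

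Cauchy's formula for $\det\big(1/(x-y)\big)_{x\in X,y\in Y}$ and the ultrametric inequality give
$$-\tfrac12g_v(X,X)-\tfrac12g_v(Y,Y)+g_v(X,Y)\le\max_\sigma\sum_xg_v(x,\sigma(x)),$$
where $\sigma$ runs over all bijections $X\to Y$. Hence $-g_v(X,X)\le-\sum_ig_v(Y_i,Y_i)+CD$. Summing over $S$ and using the height formula, we obtain
$$R\le\sum_i\sum_{v\notin S}g_v(Y_i,Y_i)+CD.$$
For $v\notin S$ one has $-\log\|f'(z)\|=\sum_c(e_c-1)\lambda_v(z,c)$. The chain rule then gives
$$g_v(Y_i,Y_i)=\sum_c(e_c-1)\sum_{l=1}^{k_i}d^{k_i-l}\lambda_v(c_l,y_i).$$
Since $\deg c_l=d^l\hh(c)+O(1)$, the sum over $v\notin S$ is at most $(Lk_i+C)d^{k_i}$.
\end{proof}

\subsection{A first bound on the period}
\begin{lemma}\label{lem:MW}
Let $\Sigma$ be a non-empty finite subset of a compact Riemann surface of genus $g$. Let $u_1,\dots,u_n$, $n\ge3$, be meromorphic functions whose values are finite and pairwise distinct outside $\Sigma$. Then the map $[u_2-u_1:\cdots:u_n-u_1]$ has degree at most $2g+|\Sigma|$.
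\end{lemma}
\begin{proof}
The fractional Dehn twist coefficient is a homogeneous quasimorphism of defect $1$ on the braid group~\cite{malyutin,IK}. It equals $1$ on the full twist, and it vanishes on braids that fix an essential arc issued from the boundary.

The monodromy at $w\in\Sigma$ is the full twist to the power $\min_j\ord_w(u_j-u_1)$, times a product $\beta_w$ of twists about disjoint curves none of which encloses all the strands. The quasimorphism vanishes on $\beta_w$. By the relation in the fundamental group, the product of $g$ commutators and of conjugates of the $\beta_w$ is the full twist to the power of the degree. Apply the quasimorphism to this identity.
\end{proof}

\begin{proposition}\label{prop:period}
Outside finitely many cycles, a point $P$ of period $n$ and degree $D$ satisfies $n\le C\log D$.
\end{proposition}
\begin{proof}
Write $P_j=f^j(P)$ and fix an active $c$. Apply Lemma~\ref{lem:MW} to $u_j=1/(P_j-c_1)$ on the curve of $P$. The set $\Sigma$ consists of the points over $S$, the points where the cycle has a collision, and the zeros of the functions $P_j-c_1$.

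We have $2g\le R+CD$. A collision involves at least $n$ ordered pairs, so by~\eqref{eq:energy} there are at most $CD\log n$ collision points. The degree in the lemma is $\sum_w\max_j\ord_w^+(P_j-c_1)+O(D)$. Over $B$, a zero of $P_j-c$ of order $m$ is a zero of $P_{j+1}-c_1$ of order at least $2m$. Over $S$ one has $\lambda_v(P_{j+1},c_1)\ge\lambda_v(P_j,c)-C$. We conclude that
\begin{equation}\label{eq:MW}
\sum_v\big\langle\max_j\lambda_v(P_j,c)\big\rangle\le C\log(nD).
\end{equation}
Now $n\hh(c)=\sum_v\langle\sum_jg_v(P_j,c)\rangle$. For $v\notin S$ at most one index $j$ contributes. For $v\in S$ let $X$ be the cycle, and order the numbers $\lambda_v(P_j,c)$ as $\lambda_1\ge\lambda_2\ge\cdots$. Then $\mathsf A_v\ge\sum_r(r-1)(\lambda_r-T)^+$, so~\eqref{eq:CS} gives
$$\sum_jg_v(P_j,c)\le C\big(1+\sqrt{\mathsf E_v\log n}\,\big)+2\sqrt n\,\lambda_1+\mathsf A_v/\sqrt n.$$
Together with~\eqref{eq:energy} and~\eqref{eq:MW} this yields $n\le C(1+\log D)^2$.

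With this bound, Lemma~\ref{lem:NA} gives $\langle g_v(P_j,c)\rangle\le CD^{-1/3}$ for $v\in S$. For $n$ large the places outside $S$ thus contribute at least $n\hh(c)/2$, and~\eqref{eq:MW} concludes.
\end{proof}

\section{Bifurcation measures near the punctures}\label{sec:2}
We now turn to complex parameters. We view $B(\C)$ as the disjoint union of the curves given by all embeddings of $k$, and we divide all measures and counts by $[k:\Q]$.

\subsection{Uniform estimates}
Set $H=\max\{e,|\psi|\}$ and $B(T)=\{\log H\le T\}$. Around each point, $t$ is a coordinate on a disk of radius $H^{-C}$. Over this disk $f$ is $H^C$-Lipschitz, the critical points are $H^{-C}$ apart, and
$$\|f'\|\ge H^{-C}\dist(\cdot,\mathrm{Crit})^{d-1}.$$
These bounds follow from the Nullstellensatz. They hold at every place $v$ of $k$, with $H$ replaced by $\gamma_v\max\{1,|\psi|_v\}$, where $\gamma_v=1$ for almost all $v$.

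The forms $\cT_p=d^{-p}(f^p)^*\omega=\omega+dd^cg_p$ converge to a current $\cT=\omega+dd^cg$. One has
\begin{equation}\label{eq:green}
|g-g_p|\le Cd^{-p}\log H\qquad(p\ge0),
\end{equation}
see~\cite[\S4.3]{favre}. With the Lipschitz bound this implies that
\begin{equation}\label{eq:holder}
g\text{ varies by at most }CTd^{-p}\text{ on sets of diameter }e^{-CpT}\text{ over }B(T).
\end{equation}
For $x\in\PP^1(\C(\bar B))$ put $\mu_x=x^*\cT$. Then $\mu_{f(x)}=d\mu_x$, and $\mu_x$ has mass $\hh(x)$, see~\cite{demarco,GV}.

\subsection{The mass near a puncture}
The next estimate uses that the family is defined over a number field. Potentials may be discontinuous at a puncture for general analytic families~\cite{DO}.

\begin{proposition}\label{prop:tail}
For $x\in\PP^1(k(\bar B))$ there exists $a>0$ such that $\mu_x\{\log H>T\}\le CT^{-1-a}$.
\end{proposition}
\begin{proof}
Fix a puncture and a local parameter $\tau$, which we may assume defined over $k$. If $f$ has potential good reduction there, the family extends after base change and conjugation. Then $\mu_x$ has a H\"older potential and the mass decays exponentially. Assume that this is not the case.

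For an algebraic series $y=\sum a_j\tau^j\in k[[\tau]]$ set
$$M_v=\sup_j\max\{1,|a_j|_v\}^{1/(j+1)},\qquad s(y)=\sum_vn_v\log M_v,$$
where $v$ runs over the places of $k$ with their usual weights. This sum is finite by Eisenstein's theorem. If $y$ has a pole, set $s(y)=s(1/y)$.

\begin{lemma}\label{lem:size}
As $p\to\infty$ one has $s(f^p(y))\le o(d^p)\,s(y)+C_p$, uniformly in $y$.
\end{lemma}

We infer the existence of $p$ and of $1<\lambda<d$ such that $s(f^j(x))\le C\lambda^j$ for all multiples $j$ of $p$. Take the largest such $j$ with $C_1\lambda^j\le T$, where $C_1$ is large. Then $f^j(x)$ has bounded spherical area on $\{|\tau|\le e^{-T/2}\}$.

Test $d^j\mu_x=f^j(x)^*\omega+dd^cg(\cdot,f^j(x))$ against a function of $\log|\tau|^{-1}$ which equals $1$ on $[T,T']$ and vanishes outside $[T/2,2T']$. By~\eqref{eq:green} the second term is bounded. Letting $T'\to\infty$, we get $\mu_x\{0<|\tau|\le e^{-T}\}\le Cd^{-j}\le CT^{-\log d/\log\lambda}$.
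\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:size}]
We may assume $y\in k[[\tau]]$. Fix non-exceptional algebraic numbers $y_1\ne y_2$ outside $k$, and view $Y_i=f^{-p}(y_i)$ as a set of Puiseux series. The series
$$w=\frac{f^p(y)-y_1}{f^p(y)-y_2}$$
is a unit. It equals $\prod_{Y_1}(y-\beta)/\prod_{Y_2}(y-\beta)$ up to a factor independent of $y$.

Write $y-\beta=b_\beta\tau^{o_\beta}(1+\cdots)$, and call $j=\max\{0,\lceil o_\beta\rceil\}$ the \emph{depth} of $\beta$. We have $j\le Cp$, since $f^p$ is $\tau$-adically $e^{Cp}$-Lipschitz. There are two cases.
\begin{itemize}
\item If $o_\beta=j$, then $b_\beta=a_j-\beta_j$, where $\beta_j$ is the coefficient of $\tau^j$ in $\beta$. Let $\gamma_\beta$ be the distance from $j$ to the next exponent of $\beta$. We group these points into \emph{classes} according to $(j,\beta_j)$.
\item If $o_\beta<j$, then $-b_\beta$ is a coefficient of $\beta$. Let $\gamma_\beta=j-o_\beta$.
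\end{itemize}
In both cases replace $\gamma_\beta$ by $\min\{1,\gamma_\beta\}$. At a place $v$, the product of all factors $(1+\cdots)^{\pm1}$ is close to $1$ as soon as
$$\log|\tau|_v^{-1}\ge\gamma_\beta^{-1}\big((j+2)\log M_v+\log^+|b_\beta|_v^{-1}\big)+C_{p,v}$$
for all $\beta$, where $\sum_vn_vC_{p,v}<\infty$. We have $h(b_\beta)\le(j+1)s(y)+C_p$, and $f^p(y)$ is a fixed M\"obius function of $w$. Estimating the radii by the last inequality and $h(w(0))$ by the product expansion, we get
$$s(f^p(y))\le C\,s(y)\sum_j(j+2)W_j+C_p,$$
$$W_j=\max\gamma_\beta^{-1}+\sum_{\text{classes}}\big(\max\gamma_\beta^{-1}+|n_1-n_2|\big).$$
Here only points of depth $j$ are counted in $W_j$, and $n_i$ is the number of points of $Y_i$ in the class.

If $\gamma_\beta<1$, the first non-integral exponent of $\beta$ has denominator at least $\gamma_\beta^{-1}$. Thus $\beta$ has at least $\gamma_\beta^{-1}$ conjugates with the same depth, class and value of $\gamma$. It follows that $W_j$ is at most three times the number of points of depth $j$.

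Let $\eta_j$ be the ball of radius $e^{-j}$ around $y$, and let $\nu$ denote the puncture. As $y_i\notin k$, the point $f^p(\eta_j)$ is not in the residue disk of $y_i$. Hence $g_\nu(\eta_j,Y_i)=g_\nu(f^p(\eta_j),y_i)=O(1)$. Subtracting this for consecutive values of $j$, we find $W_j\le C(d^pe^{-bj}+1)$. It remains to prove $W_j=o(d^p)$ for each fixed $j$.

The measure $\mu_\nu$ has no atom, and $d^{-p}Y_i$ converges to it~\cite{FRL10}. Given $\eps>0$, cover the Berkovich line by finitely many open sets of measure less than $\eps$, each the complement of finitely many disjoint closed disks. One of them contains $\eta_j$. Each of its complementary disks contains $(\mu_\nu(\text{disk})+o(1))d^p$ points of each $Y_i$, and at most $3\eps d^p$ points lie outside these disks.

The disks avoid $\eta_j$ and belong to a finite list. Therefore $\gamma_\beta\ge\gamma(\eps)>0$ for the points of depth $j$ that they contain. If a disk meets a class of depth $j$, then all its points of $Y_1\cup Y_2$ lie in that class. Counting conjugates as above, we get $W_j\le C(\eps)+o(d^p)+9\eps d^p$.
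\end{proof}

\subsection{Typical critical orbits}
Let $N$ be a large integer. A quantity is \emph{negligible} if it is $O(N^{-C})$ for every $C$.

By Proposition~\ref{prop:tail} we may fix $0<\beta\le1/2$ such that the complement of $B(N^{1-\beta})$ has $\mu_c$-measure $O(1/N)$ for every critical point $c$. A parameter is \emph{thick} if it lies in $B(N^{1-\beta}+C)$. Put
$$A=100\max_{c\text{ active}}E_c,\quad\delta=d^{-N/(1000A)},\quad\ell=\lfloor N/10\rfloor,\quad l_1=\lfloor\log N\rfloor^2.$$
On thick parameters $H^{Cl_1}=\delta^{-o(1)}$. By~\eqref{eq:holder}, $g$ varies there by a negligible amount on sets of diameter $\delta_*=\exp(-N^{1-\beta/4})$.

Our test functions are products of at most $N^C$ \emph{cutoffs} $\vartheta(u)$. Here $\vartheta:\mathbb R\to[0,1]$ is a fixed smooth function that is constant outside a bounded interval, and $dd^cu$ is a measure on a compact curve. Integration by parts shows that the Dirichlet integral of $\vartheta(u)$ and the mass of $dd^c\vartheta(u)$ are at most $C$ times the mass of $dd^cu$. We call the sum of these two quantities the \emph{cost} of a test function.

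For instance the cost is $O(d^l)$ when $u=\log\dist(c_l,c')+\mathrm{const}$, and $O(d^{l+j})$ when $u=\log\|(f^j)'(c_l)\|+\mathrm{const}$. The estimates below remain true when the thresholds are multiplied by constants, so we pass freely from sets to cutoffs.

\begin{lemma}\label{lem:comp}
Suppose $\theta$ is supported on thick parameters at which $\dist(x,x')\le\delta_*$. Then $\int\theta\,d(\mu_x-\mu_{x'})$ is at most $\mathrm{cost}(\theta)+\deg x$ times a negligible factor.
\end{lemma}
\begin{proof}
Split $\theta$ by a cutoff in $\log|x|$, so as to work in the chart $z$ or $1/z$. There the potentials of $\mu_x$ and $\mu_{x'}$ differ by a negligible amount. Integrate by parts.
\end{proof}

Set $\delta_l=\delta$ for $l\ge l_1$. For $l<l_1$ define $\delta_l$ by
$$\log\delta_l^{-1}=\frac{bN}{1+(l-\log_dN)^2},$$
where $b$ is so small that $\prod_{l<l_1}\delta_l\ge\delta^{1/d}$.

\begin{lemma}\label{lem:pass}
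Let $c,c'$ be critical points with $c$ active.
\begin{enumerate}
\item For $|\eps|\le1$ and $l\ge l_1$, the thick parameters with $\dist(f^l(c+\eps),c')\le\delta$ have negligible $\mu_{c+\eps}$-measure.
\item The thick parameters with $\dist(c_l,c')\le\delta_l$ for some $l<l_1$ such that $c_l\ne c'$ have $\mu_c$-measure $O(1/N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:comp}, for each $l$ the measure is at most a negligible term plus $d^{-l}$ times the $\mu_{c'}$-measure of a slightly larger set of the same kind. This proves (1).

For (2) put $u=-d^{-l}\log\dist(c_l,c')$. The Liouville inequality at the points where $t$ is a root of unity shows that the mean of $u$ on $\{|t|=1\}$ is bounded. Hence $u$ is at most a constant plus the logarithmic potential of a positive measure of bounded mass on $\bar B$.

By~\eqref{eq:holder} a ball of radius $r$ meets $B(T)$ in a set of $\mu_{c'}$-measure at most $CTr^{b/T}$. Jensen's inequality then gives $\mu_{c'}(B(T)\cap\{u>y\})\le CTe^{-by/T}$. Take for $T$ a power of $y$ with exponent slightly less than $1$. Proposition~\ref{prop:tail} yields $\mu_{c'}\{u>y\}\le Cy^{-1-a'}$ for some $a'>0$. Finally
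$$\sum_ld^{-l}\min\big\{1,(d^l/\log\delta_l^{-1})^{1+a'}\big\}\le C/N.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:exp}
For $|\eps|\le1$, $l_1\le l\le N$ and $j\le N$, the thick parameters with
$$\|(f^j)'(f^l(c+\eps))\|\le\delta\,d^{j/2}$$
have negligible $\mu_{c+\eps}$-measure.
\end{lemma}
\begin{proof}
Put $x=f^l(c+\eps)$ and $p=N^2$. Let $\theta(t,z)$ be the product of a cutoff for the thick parameters and a cutoff for $\{\|(f^j)'(z)\|\le\delta d^{j/2}\}$. By~\eqref{eq:green} it is enough to show that $d^{-l}\int\theta(t,x)\,x^*\cT_p$ is negligible.

Let $\bar\theta(t)$ be the integral of $\theta\,\cT_p$ over the fiber of $t$. On a fiber $\theta$ has cost $O(d^j)$. Replacing $\cT_p$ by $\cT_{j+l_1}$ and using~\eqref{eq:green}, we get
$$\bar\theta\le H^{Cl_1}\delta^2+Cd^{-l_1}\log H,$$
which is negligible.

Next put $\sigma=e^{-N^4}$ and
$$w=\tfrac12\log(\dist(z,x)^2+\sigma^2)-g_p(t,z)-g_p(t,x).$$
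Then $|w|\le CN^4$ over the thick parameters. The form $\Omega=\cT_p+x^*\cT_p+dd^cw$ is positive, where $x^*\cT_p$ is pulled back from $B$. It differs from the current of integration on the graph of $x$ by $dd^c$ of a function whose $L^1$ norm on fibers is $O(\sigma)$. The $C^2$ norm of $\theta\,\cT_p$ is at most $e^{CN^3}$, and $\cT_p\wedge\cT_p=0$. Up to a negligible error we thus have
$$\int\theta(t,x)\,x^*\cT_p=\int\theta\,\Omega\wedge\cT_p=\int\bar\theta\,x^*\cT_p-\int d\theta\wedge d^cw\wedge\cT_p.$$

The negative part of $dd^cw\wedge\cT_p$ has mass $O(d^l)$. By the Chern--Levine--Nirenberg argument, $\int dw\wedge d^cw\wedge\cT_p\le N^Cd^l$ over the support of $\theta$.

On the other hand $\cT_p$ is the average of the curves $d^{-p}[f^p=y]$. On such a curve each function $f^i(z)$ with $i\le p$ has degree $O(d^p)$, so $\theta$ has cost $O(Nd^p)$. Hence $\int d\theta\wedge d^c\theta\wedge\cT_p\le CN$. By Cauchy--Schwarz the last integral in the previous display is at most $N^Cd^{l/2}$.
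\end{proof}

We write $\dot c_l$ for the derivative of $c_l$ with respect to $t$.

\begin{lemma}\label{lem:steep}
For $c$ active there is a test function $\chi_c$ of cost $O(d^\ell)$, equal to $1$ on the thick parameters outside a set of negligible $\mu_c$-measure, with the following property. If $t_0$ is thick and $\chi_c(t_0)>0$, there exists $m\in[l_0,\ell]$ such that on the disk $|t-t_0|\le\delta^{150}$:
\begin{enumerate}
\item $\|\dot c_l\|\le\delta^{-11}$ for all $l\le m$;
\item in one of the charts $z$, $1/z$, the point $c_m$ has modulus at most $2$, and $\dot c_m=\Theta(1+O(\delta))$ for a constant $\Theta$ with $\delta^{-10}\le|\Theta|\le\delta^{-12}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose at most $\delta^{-201}$ disks $\Delta$ of radius $\delta^{100}$ such that the disks $\frac1{10}\Delta$ cover the thick parameters and the disks $2\Delta$ have bounded overlap. Let $m(\Delta)$ be the first index $m$ with $\sup_\Delta\|\dot c_m\|>C_1\delta^{-10}$, or $\ell$ if there is none up to $\ell$.

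Then (1) holds on $\Delta$. The potential of $\mu_{c_m}$ thus has negligible oscillation on $\Delta$, so $d^m\mu_c(\frac12\Delta)$ is negligible.

Call $\Delta$ bad if there is no such first index, or if $\dot c_m$, computed in the chart of (2), takes one of the values $0,\delta^{-10},\infty$ on $2\Delta$. There are $O(d^m)$ bad disks with $m(\Delta)=m$, since $\dot c_m$ has degree $O(d^m)$ and $\delta^{-201}\le d^\ell$. The union of the bad disks $\frac12\Delta$ therefore has negligible measure.

On the other disks, Schottky's theorem gives $|\dot c_m|\ge\delta^{-10}$ on $\Delta$ if $C_1$ is large. Then (2) follows from the gradient estimate for the harmonic function $\log|\dot c_m|$. Take for $\chi_c$ a product of bump functions that vanishes on the bad disks $\frac15\Delta$ and equals $1$ outside the bad disks $\frac12\Delta$.
\end{proof}

\section{Slices of a periodic curve}\label{sec:3}
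From now on $P$ is a point of large period $n$ and degree $D$, and $N=\lfloor\log_dD\rfloor$. We have $N\le n\le CN$ by Proposition~\ref{prop:period}.

Consider all points obtained from $P$ by applying $f$ and the Galois group of $\bar K$ over $k(\bar B)$. Let $\sD\ge D$ be their number, and let $\cC\to\bar B$ be the smooth projective curve of degree $\sD$ that they define. All its geometric components have degree $D$ and ramification $R$. The map $f$ induces an automorphism of $\cC$ over $\bar B$. We regard $P_j=f^j(P)$ as a function on $\cC$, of degree $O(\sD)$.

Fix an active critical point $c$, and put $\zeta=P_0-c$ and $J=N-l_1$.

\subsection{Equidistribution}
At a point $s\in\cC(\bar\Q)$ over $B$ each $P_j(s)$ is periodic, so $h(P_j(s))\le C(1+h(t(s)))$.

Let $G$ be a function on $\cC$ that is non-constant on each component and has degree at most $M\sD$. Suppose $h(G(s))\le M$ whenever $t(s)$ is a root of unity. By Zhang's inequality~\cite{zhang}, the cycle $(t,G)_*\cC$ has height $O(M^2\sD)$. The arithmetic B\'ezout theorem~\cite{BGS} then gives
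\begin{equation}\label{eq:bezout}
\sum_{G(s)=\eps}h(t(s))\le CM^2\sD\,(1+h(\eps)).
\end{equation}

\begin{proposition}\label{prop:equi}
Let $e^{-N^3}\le r\le1$. Let $\theta_\eps$ be test functions depending continuously on $\eps$, supported on thick parameters, $e^{N^4}$-Lipschitz and of cost at most $N^Cd^J$. Then the average over $|\eps|=r$ of
$$\frac1\sD\sum_{\zeta(s)=\eps}\theta_\eps(t(s))-\int\theta_\eps\,d\mu_{c+\eps}$$
is negligible.
\end{proposition}
\begin{proof}
By continuity we may assume that $r$ is a rational power of $2$. We may also replace the circle by the Galois orbit of $\eps=r\xi$, where $\xi$ is a root of unity of large prime order. Then $\eps$ is generic and $h(\eps)\le N^3$.

The points of $\zeta^{-1}(\eps)$ over $B$ are simple and have distinct projections $t_1,\dots,t_q$. For $v\in S$, the point $c+\eps$ is arbitrarily close to the ball $\{|z-c|_v\le1\}$ in the Berkovich topology. The height formula and Lemma~\ref{lem:NA}(1) thus give
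$$q=\sD\big(\hh(c+\eps)+O(D^{-1/3})\big).$$
Moreover $\hh(c+\eps)$ is bounded below, as it is arbitrarily close to its value at a transcendental $\eps$. By~\eqref{eq:bezout} the mean height of the points $t_i$ is $O(N^3)$.

Put $p=N^5$ and $X=f^p(c+\eps)$. Let $\bar L$ be the nef adelic line bundle $X^*\mathcal O(1)/\deg X$, with the Fubini--Study metric at infinity.

At each place $v$, take the open disk around $t_i$ of radius
$$r_{i,v}=\big(\gamma_v\max\{1,|\psi(t_i)|_v\}\max\{1,|\eps|_v\}\big)^{-Cp},$$
with $\gamma_v\ge e$ at infinity. On this disk $X$ is $r_{i,v}^{-1}$-Lipschitz. The Green functions $\log^+(r_{i,v}/|t-t_i|_v)$, extended by zero, make $t_i$ an adelic divisor $\bar t_i$. We have
$$\bar t_i\cdot\bar t_j\ge0\quad(i\ne j),\qquad\bar t_i^{\,2}=\sum_vn_v\log r_{i,v},\qquad\bar L\cdot\bar t_i\le\frac{C(1+h(t_i))}{\deg X}.$$
The last inequality holds because $X(t_i)$ is periodic, and the curvature of $\bar L$ does not charge these disks at finite places.

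By the arithmetic Hodge index theorem~\cite{YZ}, an adelic line bundle of degree zero on a curve has non-positive square. Apply it to $q^{-1}\sum\bar t_i-\bar L+\lambda\theta$, where $\theta$ is given by the functions $\theta_\eps$ at the Archimedean places, and optimize in $\lambda\in\mathbb R$. The integrals of $\theta$ against the curvatures of $q^{-1}\sum\bar t_i$ and of $\bar L$ then differ by at most $(N^Cd^J/q)^{1/2}$, which is negligible. The first curvature is carried by circles of radius at most $e^{-p}$ around the points $t_i$. The second is compared with $\mu_{c+\eps}/\hh(c+\eps)$ by~\eqref{eq:green}.
\end{proof}

\subsection{Simultaneous approach to two critical points}
Proposition~\ref{prop:equi} says nothing about $P_i$ for $i>J$. For these indices we use the Liouville inequality.

Let $c'\ne c_i$ be critical, put $F=P_i-c'$, and define
$$\kappa_i(\cC)=\sum\min\{\ord_s\zeta,\ord_sF\},$$
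where the sum runs over the common zeros of $\zeta$ and $F$ over $B$. Such a zero is superattracting, so $\cC$ is unramified there and the parameter determines both $\cC$ and $s$. The function $c_i-c'$ vanishes there at least to the order being counted. For fixed $i,c,c'$ we get
\begin{equation}\label{eq:kappa}
\sum_{\cC}\kappa_i(\cC)\le Cd^i,
\end{equation}
where the sum is over all periodic curves $\cC$ as above.

Let $\lambda$ run over the primitive roots of unity of a large prime order, and put $G_\lambda=\zeta+\lambda F$.

\begin{proposition}\label{prop:liou}
Let $0<r\le1$. On average over $\lambda$ and over $|\eps|=r$, the number of points over $B(N^{1/10})$ with $G_\lambda=\eps$ and $|\zeta|\le\delta^2$ is at most $\kappa_i(\cC)+CN^{-4/5}\sD$.
\end{proposition}
\begin{proof}
Put $M=\lfloor N^{1/10}\rfloor$, $Z=\psi^M\zeta$ and $\Lambda=\log\delta^{-1}$. The function $\phi=\min\{\Lambda,\log^+|Z|^{-1}\}$ equals $\Lambda$ at the points we count.

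Write $\mathsf h_r$ for the Haar measure on the circle of radius $r$. Then $dd^c\phi\le Z^*\mathsf h_1$. Integrating by parts against $\log^+(r/|G_\lambda|)$ on $\cC$ gives
$$\int\phi\,G_\lambda^*\mathsf h_r\le\sum_{G_\lambda(s)=0}\phi(s)\ord_sG_\lambda+\int\log^+|G_\lambda|^{-1}\,Z^*\mathsf h_1.$$
We average this over $\lambda$. To bound the last integral, approximate $\mathsf h_1$ by Galois orbits of roots of unity. The Liouville inequality and~\eqref{eq:bezout} show that it is $O(M^2\sD)$.

There are three kinds of zeros of $G_\lambda$, and we use that $\lambda$ is generic.
\begin{itemize}
\item The common zeros of $\zeta$ and $F$ over $B$ contribute at most $\Lambda\kappa_i(\cC)$.
\item At the other zeros over $B$ we have $Z\ne0$. They contribute $O(M\sD)$ by the Liouville inequality and~\eqref{eq:bezout}.
\item At a zero over $v\in S$ with $\phi>0$ we have $\lambda_v(P_0,c)\ge M$ and $\ord G_\lambda\le\ord\zeta$. By Lemma~\ref{lem:NA}(2) and (3), these zeros contribute a negligible multiple of $\sD$.
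\end{itemize}
Divide by $\Lambda$, which is comparable to $N$.
\end{proof}

\section{Monodromy around small circles}\label{sec:4}
\subsection{The space of circles}
Consider the pairs $(s,u)$, where $s\in\cC(\C)$ lies over a thick parameter and $\delta^{3A}\le|u|\le\delta^{2A}$. Such a pair defines the circle through $t(s)$ with center $t(s)-u$. Let $k(s,u)$ be the number of turns after which its lift through $s$ closes up.

We endow the space of pairs with the measure
$$d\sm=\frac{dA(s)\,d\nu(u)}{\sD\,\pi|u|^2}.$$
Here $dA$ is the area in the coordinate $t$, and $\nu$ is the probability measure under which $\log|u|$ and $\arg u$ are uniform. Both $\sm$ and $k$ are invariant under $f$.

For a given circle, the sum of $1-1/k$ over a fiber is the least number of transpositions whose product is the monodromy. It is therefore at most the ramification over the enclosed disk. Integrating over the centers and using Proposition~\ref{prop:R}, we obtain
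\begin{equation}\label{eq:mono}
\int(1-1/k)\,d\sm\le R/D\le LN+C.
\end{equation}

\subsection{Circles produced by a critical point}
\begin{proposition}\label{prop:events}
For each active $c$ there is a set $\cE_c$ of pairs with the following properties.
\begin{enumerate}
\item One has $\sm(\cE_c)=E_c\hh(c)+O(1/N)$. For $1\le T\le N^{1/10}$, the part of $\cE_c$ over $\{\log H>T\}$ has measure at most $C/T$.
\item One has $k\ge E_c$ on $\cE_c$.
\item If $(s,u)\in\cE_c$, then at the point $s$
$$H^{-CN}\le|\zeta|\le\delta^2,\qquad|d\log\zeta|\ge\frac{|dt|}{C|u|},$$
and $\dist(P_i,c')\ge\delta/2$ for all $1\le i\le\ell$ and all critical points $c'\ne c_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $E=E_c$ and $\Lambda_{l,l'}=\|(f^{l'-l})'(c_l)\|$.

\smallskip
\emph{Step 1: regular parameters.} A thick parameter $t_0$ is \emph{regular} if
\begin{itemize}
\item $\chi_c(t_0)>0$;
\item $\dist(c_l,c')\ge\delta_l$ whenever $1\le l\le\ell$ and $c'\ne c_l$ is critical;
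\item $\Lambda_{l,l'}\ge\delta$ for $l_1\le l\le l'\le\ell$.
\end{itemize}
By \S\ref{sec:2} the other parameters have $\mu_c$-measure $O(1/N)$. At a regular parameter, $\Lambda_{l,l'}\ge\delta^3$ for all $l_0\le l\le l'\le\ell$.

This gives the following \emph{shadowing property}. Suppose $l_0\le p\le\ell$, $|t-t_0|\le\delta^{20}$ and $\dist(y,c_p(t_0))\le\delta^{20}$. Then there is a unique $f_t$-orbit $x_{l_0},\dots,x_p=y$ that is $\delta^2$-close to the orbit of $c(t_0)$, and it is holomorphic in $(t,y)$. Its derivative products are $(1+O(\delta))\Lambda_{l,l'}$, and $\|\partial_tx_l\|\le\delta^{-4}$.

Indeed, a backward induction gives
$$\dist(x_l,c_l(t_0))\le\frac{2\dist(y,c_p(t_0))}{\Lambda_{l,p}}+\sum_{l<l'\le p}\frac{H^C|t-t_0|}{\Lambda_{l,l'}}\le\delta^{16},$$
so that each step has distortion at most $H^C\delta^{15}$.

We sort the regular parameters according to $\Lambda=\Lambda_{l_0,\ell}\le H^{CN}$. Cut $\mathbb R$ into intervals of length $\log\delta^{-1}$, placed so that $\log\Lambda$ is within $3$ of an endpoint only on a set of $\mu_c$-measure $O(1/N)$. We obtain at most $N^2$ test functions $\theta_q$ of cost at most $N^Cd^\ell$, supported on regular parameters, with
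$$\sum_q\int\theta_q\,d\mu_c\ge\hh(c)-C/N.$$
On different supports the values of $\log\Lambda$ differ by at least $1$.

Choose $r_q$ with $\delta^{4A+2}\le r_q^E\Lambda\le\delta^{4A}$ on the support of $\theta_q$. It may be taken anywhere in some interval $[r,2r]$. For $|\eps|=r_q$, the orbit of $c+\eps$ shadows that of $c$ up to time $\ell$ on this support, and $\dist(f^\ell(c+\eps),c_\ell)\le\delta^{4A-1}$.

Apply Lemma~\ref{lem:comp} to $f^\ell(c+\eps)$ and $c_\ell$, and then Proposition~\ref{prop:equi}. Up to a negligible error, the average over $|\eps|=r_q$ satisfies
\begin{equation}\label{eq:start}
\frac1\sD\sum_{\zeta(s)=\eps}\theta_q(t(s))=\int\theta_q\,d\mu_c.
\end{equation}
We call \emph{starting points} the points $s$ with $|\zeta(s)|=r_q$ and $\theta_q(t(s))>0$.

\smallskip
\emph{Step 2: the function $P_\ell$ moves slowly.} Put
$$\upsilon=\log\frac{\|dP_\ell\|}{\delta^{5A}|d\log\zeta|+\delta^{-3}|dt|}.$$
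Let $\mathcal U$ be the set of points over thick parameters with $e^{-N^3}\le|\zeta|\le1$. We claim that $\mathcal U\cap\{\upsilon>0\}$ has area a negligible multiple of $\sD$ for the metric $|d\log\zeta|$.

Let $p=\lfloor N/2\rfloor$. By Lemma~\ref{lem:exp} and Proposition~\ref{prop:equi}, outside a set of such area we have $\|(f^j)'(P_\ell)\|\ge\delta d^{j/2}$ for all $j\le p-\ell$. Since $P_p$ has degree $O(\sD)$, we may also assume $\|dP_p\|\le\delta^{-1}|d\log\zeta|$. The chain rule then gives
$$\|dP_\ell\|\le\delta^{-2}d^{-(p-\ell)/2}|d\log\zeta|+\delta^{-2}|dt|,$$
which proves the claim.

The measure $dd^c\upsilon$ has mass $O(N\sD)$, since $\cC$ has $O(N\sD)$ branch points. Hence the Dirichlet integral of $\upsilon$ on $\{0\le\upsilon\le1\}$ is $O(N\sD)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cross}
\frac1\sD\int_{\mathcal U\cap\{0\le\upsilon\le1\}}|d\upsilon|\,|d\log\zeta|\quad\text{is negligible.}
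\end{equation}
We choose $r_q$ so that, on average over $\arg\zeta$, the number of starting points with $\upsilon>0$ is also a negligible multiple of $\sD$.

\smallskip
\emph{Step 3: a normal form.} Let $s_0$ be a starting point over $t_0$. Take $m$, $\Theta$ and the chart from Lemma~\ref{lem:steep}, and put $W=P_m-c_m$ and $U=-W/\Theta$. At $s_0$ we have $|W|\Lambda_{m,\ell}\ge\delta^{4A+3}$ and $|U|\le\delta^{4A}$.

Consider a path from $s_0$ on which $\upsilon\le1$ and $|U(s_0)|/2\le|U|\le3\delta^{2A}$. Assume that its length is at most $N^4$ for $|d\log\zeta|$ and at most $\delta^A$ for $|dt|$. We claim that along this path
\begin{equation}\label{eq:normal}
dU=(1+O(\delta))\,dt,\qquad d\log U=(1+O(\delta))\,E\,d\log\zeta.
\end{equation}

Since $\upsilon\le1$, the point $P_\ell$ stays within $\delta^{60}$ of $c_\ell(t_0)$. By continuity $P_{l_0},\dots,P_\ell$ is the shadowing orbit of Step 1. It follows that
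$$\|dP_m\|\le\delta^{-4}|dt|+2\Lambda_{m,\ell}^{-1}\|dP_\ell\|\le\delta^{-7}|dt|+\delta\,|W|\,|d\log\zeta|.$$
By Lemma~\ref{lem:steep}(1), $c_{l_0}(t),\dots,c_m(t)$ is also a shadowing orbit, with $p=m$. Therefore
$$P_{l_0}-c_{l_0}=W\cdot Q(t,P_m,c_m),$$
where $Q$ is the divided difference of the inverse branch. This function is constant up to a factor $1+O(\delta)$ on a polydisk of radius $\delta^{21}$, so the derivatives of $\log Q$ are $O(\delta^{-21})$.

On the other hand $P_{l_0}-c_{l_0}=\alpha(t)\zeta^E(1+O(H^C\zeta))$, where $\alpha$ is a unit on $B$. In particular $|\zeta|\le\delta^2$ along the path. Taking logarithmic derivatives and multiplying by $W$, we get
$$(1+O(\delta))\,EW\,d\log\zeta=dW+O(\delta)\big(|dt|+|dP_m|+|\Theta\,dt|\big).$$
Since $dW=dP_m-(1+O(\delta))\Theta\,dt$ and $|\Theta|\ge\delta^{-10}$, the claim~\eqref{eq:normal} follows.

\smallskip
\emph{Step 4: counting circles.} From a starting point, follow the ray on which $\arg\zeta$ is constant and $|\zeta|$ increases, until $|U|=2\delta^{2A}$. By~\eqref{eq:normal} the assumptions of Step 3 persist as long as $\upsilon\le1$. By~\eqref{eq:cross}, the rays on which $\upsilon$ reaches $1/2$ make a negligible contribution to~\eqref{eq:start}. We discard them.

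The remaining rays are disjoint. For a given $q$ this is clear for almost every value of $\arg\zeta$. The index $q$ itself is determined by $\|(f^{\ell-l_0})'(P_{l_0})\|$ at any point of the ray.

Consider the pairs $(s,u)$ where $s$ lies on one of these rays and
$$|U(s)-u|\le(1-N^{-2})|u|.$$
Fix $\rho=|u|$ and put $y=|U|/\rho$. Let $\varpi(y)$ be the proportion of arguments of $u$ satisfying this condition. Then $\int y\,\varpi(y)\,dy=\frac12(1-N^{-2})^2$. By~\eqref{eq:normal},
$$dA=(1+O(\delta))\,E\rho^2\,y\,dy\,d\arg\zeta.$$
In view of~\eqref{eq:start}, these pairs have $\sm$-measure at least $E\hh(c)-C/N$.

Now lift $E$ turns of the circle, starting from $s$. As long as $\upsilon\le1$, formula~\eqref{eq:normal} applies. Thus $U$ follows the circle of center $U(s)-u$ and radius $\rho$ up to an error $O(\delta\rho)$. In particular $|d\log\zeta|\ge|dt|/(C\rho)$.

Rotation along the lifted circles preserves $dA\otimes d\arg u$. The measure of the pairs for which $\upsilon$ climbs from $1/2$ to $1$ is therefore at most a constant times the quantity in~\eqref{eq:cross}. We discard these pairs as well.

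For the remaining pairs, $\arg U$ increases by $2\pi+o(1)$ at each turn, so $\arg\zeta$ increases by $2\pi/E+o(1)$. The lift cannot close up before $E$ turns. This proves (2), and (3) follows from Step 3 and the choice of $r_q$.

Finally multiply the functions $\theta_q$ by a cutoff for $B(T)$. The same count shows that the pairs over $B(T+C)$ have measure at least $E\hh(c)-C/T-C/N$. We remove the pairs with the largest values of $H$ until the total measure is $E\hh(c)-C/N$. This gives (1).
\end{proof}

\subsection{Circles shared by two indices}
For active critical points $c$ and $c'\ne c_i$, put
$$o_i=\sm\big(\cE_c\cap f^{-i}(\cE_{c'})\big).$$

\begin{proposition}\label{prop:overlap}
The number $o_i$ is zero for $1\le i\le\ell$ and negligible for $\ell<i\le J$. For all $i$ and all $1\le T\le N^{1/10}$,
$$o_i\le C\Big(T\,\frac{\kappa_i(\cC)}\sD+TN^{-4/5}+\frac1T\Big).$$
\end{proposition}
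\begin{proof}
On the set in question we have $|F|=|P_i-c'|\le\delta^2$. The first claim thus follows from Proposition~\ref{prop:events}(3).

Integrate the inequality $|d\log\zeta|\ge|dt|/(C|u|)$ with respect to $u$. It shows that the measure of a subset of $\cE_c$ is at most $C/(N\sD)$ times the area of its projection to $\cC$ for the metric $|d\log\zeta|$. The second claim then follows from Lemma~\ref{lem:pass}(1) and Proposition~\ref{prop:equi}.

For the third, we may restrict to $B(T)$ at the cost of $C/T$. Put $r=\max\{|\zeta|,|F|\}$, so that $e^{-CTN}\le r\le\delta^2$ and $|G_\lambda|\le2r$. Proposition~\ref{prop:events}(3), applied to both $c$ and $c'$, shows that the average of $|dG_\lambda|^2$ over $\lambda$ is at least $r^2|dt|^2/(C|u|^2)$. Integrating with respect to $u$, we bound the measure by the average over $\lambda$ of
$$\frac C{N\sD}\int_{e^{-CTN}}^1\Big(\frac1{r'^2}\int_{\{|G_\lambda|\le r',\ |\zeta|\le\delta^2,\ \log H\le T\}}|dG_\lambda|^2\Big)\frac{dr'}{r'}.$$
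By Proposition~\ref{prop:liou}, the average of the inner term is at most $C(\kappa_i(\cC)+N^{-4/5}\sD)$.
\end{proof}

\section{Proof of the main theorems}
\subsection{Gaps between consecutive indices}
An \emph{event} of a pair $(s,u)$ is a couple $(j,c)$, with $j\in\mathbb Z$ and $c$ active, such that $f^j(s,u)\in\cE_c$. The set of events is $n$-periodic, and there is at most one event for each $j$.

The \emph{gap} of the event $(j,c)$ is the least $i\ge1$ for which there is an event $(j+i,c')$ with $c'\ne c_i$. It is at most $n$. The gap of the event $(0,c)$ defines a function $\mathrm{gap}$ on $\cE_c$. Put
$$w_c=\frac1{E_{f(c)}}-\frac1{E_c}=\frac{e_c-1}{E_c}.$$

\begin{proposition}\label{prop:gap}
One has $\sum_c\int_{\cE_c}|\mathrm{gap}-N|\,d\sm\le C$.
\end{proposition}
\begin{proof}
Fix a pair and an integer $p$, and consider the events $(j,c)$ with $j\le p<j+\mathrm{gap}$. If $(j,c)$ is the first of them, all the others have the form $(j+i,c_i)$. Their weights therefore telescope, and add up to at most $1-1/E_c\le1-1/k$.

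Summing over $p$ in one period, we obtain
\begin{equation}\label{eq:period-sum}
\sum_{\text{events mod }n}w_c\cdot\mathrm{gap}\le n(1-1/k).
\end{equation}
We integrate this inequality, using the invariance of $\sm$ and~\eqref{eq:mono}:
$$\sum_cw_c\int_{\cE_c}\mathrm{gap}\,d\sm\le LN+C.$$
By Proposition~\ref{prop:events}(1) we have $\sum_cw_c\,\sm(\cE_c)=L+O(1/N)$. Hence
$$\sum_cw_c\int_{\cE_c}(\mathrm{gap}-N)\,d\sm\le C.$$

It remains to bound the negative part, which is at most a constant times $\sum_{c,c'}\sum_{i<N}(N-i)\,o_i$. The indices $i\le J$ give a negligible contribution. For $J<i<N$, take $T=\min\{N^{1/10},d^{(N-i)/2}\}$ in Proposition~\ref{prop:overlap}. By~\eqref{eq:kappa} we get
$$o_i\le C\big(d^{-(N-i)/2}+N^{-1/10}\big).$$
Since $N-J=l_1\le(\log N)^2$, the sum is bounded.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:gap} and the invariance of $\sm$, there is a pair with at least one event for which the mean of $|\mathrm{gap}-N|$ over its events is at most $C$. By~\eqref{eq:period-sum} and the bound $n\le CN$, this pair has boundedly many events in a period. All its gaps are thus $N+O(1)$.

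Start from an event $(j_0,c)$, and move forward by successive gaps to events at indices $j_1<j_2<\cdots$. Let $r$ be the first index with $j_r\ge j_0+n$. If $j_r>j_0+n$, then the event $(j_0+n,c)$ lies inside the previous gap. So $c$ belongs to the forward orbit of the critical point at $j_{r-1}$, and $j_0+n-j_{r-1}<l_0$.

In both cases $n=qN+O(1)$ with $q=r$ or $q=r-1$. As $N\le n\le CN$, we have $1\le q\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:gap} there exist active points $c,c'$ and an index $i=N+O(1)$, with $c'\ne c_i$, such that $o_i\ge b$. Take for $T$ a large constant in Proposition~\ref{prop:overlap}. For $N$ large this gives $\kappa_i(\cC)\ge b\,\sD$, with a smaller value of $b$.

For a given $N$ there are boundedly many possible triples $(i,c,c')$. By~\eqref{eq:kappa}, the sum of the degrees $\sD$ over all curves $\cC$ with this value of $N$ is $O(d^N)$. In other words, $O(d^N)$ periodic points have degree in $[d^N,d^{N+1})$. Bounded values of $N$ account for finitely many points by Proposition~\ref{prop:period}. Summing over $N$ concludes the proof.
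\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $n$ and $q$. By Theorem~\ref{thm:C} there are $O(d^{n/q})$ periodic points of degree at most $Cd^{n/q}$. Those of degree at least $C^{-1}d^{n/q}$ thus form boundedly many Galois orbits. By Theorem~\ref{thm:B} only boundedly many values of $q$ occur.
\end{proof}

\section{Questions}
Our constants depend on the family, notably through the exponent in Proposition~\ref{prop:tail}.

\begin{qst}
Can the constant in Theorem~\ref{thm:A} be bounded in terms of $d$ alone, when $n$ is large enough in terms of $f$?
\end{qst}

A component with $q>1$ contains many parameters at which two critical points belong to the same cycle. We only had to count these parameters, not to explain them.

\begin{qst}
For $n$ large, does every such component come from a curve in $\PP^1\times\PP^1$ that is periodic under $(f,f)$ and is not the graph of an iterate?
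\end{qst}

\end{document}
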